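\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemme}{Lemma}
\newtheorem{coro}{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\jj}{\mathbf{j}}
\newcommand{\tj}{\tilde{\mathbf{j}}}
\newcommand{\dt}{\partial_t}
\newcommand{\BB}{\mathcal{B}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Vortices for general data]{Vortices of the complex Ginzburg--Landau equation: general data, collisions and splittings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the complex Ginzburg--Landau equation in the plane, in the regime where friction and gyroscopic forces on a vortex are comparable. Assuming only a logarithmic bound on the initial energy, we describe the vortices for all times. Their energy is quantized, and they follow an explicit differential system except at finitely many collision or splitting times.
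\end{abstract}

\maketitle

\section{Introduction}

This article deals with the limit $\eps\to0$ in the equation
\begin{equation}\label{CGL}\tag{CGL$_\eps$}
(k+\ii)\,\dt u_\eps=\Delta u_\eps+\frac1{\eps^2}u_\eps(1-|u_\eps|^2),\qquad k=\frac\delta L,\quad L=|\log\eps|,
\end{equation}
where $u_\eps:\R_+\times\R^2\to\mathbb C$ and $\delta>0$ is fixed. Vortices are detected by the energy density and by the Jacobian,
\[
e_\eps(u)=\frac{|\nabla u|^2}2+\frac{(1-|u|^2)^2}{4\eps^2},\qquad Ju=\frac12\curl\jj(u),\qquad \jj(u)=u\times\nabla u .
\]
We write $E_\eps(u,B)=\int_Be_\eps(u)$.

The motion law was established by Miot \cite{Mi} in the plane and by Kurzke, Melcher, Moser and Spirn \cite{KMMS1} in bounded domains. Both works treat vortices of degree $\pm1$, before the first collision, for data whose energy exceeds that of the vortices by $o(1)$. In bounded domains an excess $O(1)$ was later allowed \cite{KMMS2}; collisions are left open there. Variants with forcing terms are studied in \cite{ST,Ch}.

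Much more is known for the heat flow, obtained by deleting $\ii$ from \eqref{CGL}. Bethuel, Orlandi and Smets \cite{BOS1,BOS2,BOS3} described its vortices for all times assuming only an energy of order $L$, and Serfaty \cite{Se} analysed collisions in bounded domains. These arguments do not apply to \eqref{CGL}. As observed in \cite{KMMS2}, the right-hand side of the equation is no longer small. Moreover there is no maximum principle, and the virial identity for the vortices is lost. Our purpose is to prove the counterpart of the theorem of Bethuel, Orlandi and Smets for \eqref{CGL}.

\subsection{Cauchy problem and energy bound}
Let $\mathcal V$ be the set of $U\in L^\infty(\R^2,\mathbb C)$ such that $1-|U|^2$, $\nabla|U|$ and all $\nabla^mU$, $m\ge2$, belong to $L^2$. By \cite[Theorem 1 and Appendix]{Mi}, each $u_\eps^0\in U+H^1$ with $U\in\mathcal V$ generates a unique global solution with $u_\eps-U\in C(\R_+,H^1)$. It is smooth for $t>0$, and $u_\eps-U\in C((0,\infty),H^2)$. Our only assumption on such data is
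\begin{equation}\label{H}\tag{H}
\sup_{x\in\R^2}E_\eps\big(u^0_\eps,B(x,\sqrt L)\big)\le M_0L .
\end{equation}
It holds if the total energy is at most $M_0L$, and it allows a nonzero degree at infinity. (A uniformly local bound, on unit balls, was used for the heat flow in \cite{CC}.) As we shall see, \eqref{H} implies that along a subsequence, in $\mathcal D'(\R^2)$,
\begin{equation}\label{data}
Ju^0_\eps\to J_0=\pi\sum_{i=1}^ld_i^0\delta_{a_i^0},\qquad \jj(u_\eps^0)(\sqrt L\,\cdot)\to\jj_\infty ,
\end{equation}
with distinct points $a_i^0$, integers $d_i^0$, and $\jj_\infty$ uniformly locally in $L^2$. We define the \emph{drift}
\[
c(t)=\frac\delta{4\pi t}\int_{\R^2}e^{-\delta|y|^2/4t}\,\jj_\infty(y)\,dy .
\]
It is smooth for $t>0$, and $\sqrt t\,c(t)\to0$ as $t\to0$. It vanishes if, for every $A>1$, the initial energy in $B(A\sqrt L)\setminus B(\sqrt L/A)$ is $o(L)$.

\subsection{Statement of the result}
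We identify $\R^2$ with $\mathbb C$ and set
\[
W(a)=-\pi\sum_{i\ne j}d_id_j\log|a_i-a_j| .
\]

\begin{thm}\label{main}
Assume \eqref{H} and \eqref{data}. After extraction of a subsequence, there are times
\[
0=\tau_0<\tau_1<\dots<\tau_n<\tau_{n+1}=\infty,\qquad n\le\tfrac12\textstyle\sum_i(d_i^0)^2,
\]
and on each interval $(\tau_m,\tau_{m+1})$ finitely many smooth paths $a_i(t)$, distinct at each time, with degrees $d_i\in\mathbb Z\setminus\{0\}$, such that the following holds.

\textup{(i)} In $\mathcal D'(\R^2)$, locally uniformly in $t\in(\tau_m,\tau_{m+1})$,
\[
\frac{e_\eps(u_\eps(t))}L\to\pi\sum_id_i^2\,\delta_{a_i(t)},\qquad Ju_\eps(t)\to\pi\sum_id_i\,\delta_{a_i(t)} .
\]

\textup{(ii)} The paths are $\frac12$-H\"older up to the times $\tau_m$, and they solve
\begin{equation}\label{ODE}
\pi d_i(\delta d_i+\ii)\,\dot a_i=-\nabla_{a_i}W(a)-2\pi\ii\,d_i\,c(t).
\end{equation}

\textup{(iii)} Let $m\geq1$ and $a\in\R^2$. The degrees $d_i^-$ of the paths ending at $(\tau_m,a)$ and the degrees $d_j^+$ of those starting there satisfy
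\[
\sum_id_i^-=\sum_jd_j^+=:d,\qquad \sum_i(d_i^-)^2\ge d^2\ge\sum_j(d_j^+)^2 .
\]
The first inequality is strict if at least two paths end there, and the second is strict if at least two paths start there.

\textup{(iv)} The paths starting at $(0,a)$ satisfy $\sum_jd_j^+=d$ and $\sum_j(d_j^+)^2\le d^2$, where $\pi d=J_0(\{a\})$. The Jacobians converge locally uniformly in $t\in[0,\infty)$.
\end{thm}

If $d=0$ in (iii) or (iv), no path starts from $a$. If $d=\pm1$, exactly one does, and it has degree $d$. This gives a uniqueness statement.

\begin{coro}\label{cor}
Assume \eqref{H}, and that \eqref{data} holds for the whole family with $d_i^0=\pm1$. Then the whole family converges to the solution of \eqref{ODE} issued from $(a_i^0,d_i^0)$, up to its first collision. Convergence persists through all collisions of total degree $0$ or $\pm1$, each being replaced by no vortex or by one vortex. If $l\le5$, it holds for all times.
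\end{coro}

The well-prepared data of \cite{Mi} satisfy these hypotheses with $c=0$ (see \cite[Sections 3 and 5]{Mi}), and \eqref{ODE} is then the law found there. Thus that law survives any excess energy $O(L)$ located at distance $o(\sqrt L)$ from the origin.

The order $L$ in \eqref{H} is optimal. Multiply the radial vortex of degree one by $\exp(\ii A\sqrt L\,\psi(x/\sqrt L))$, where $\psi=x_1g(|x|)\in C_c^\infty$, $g\ge0$, $g\not\equiv0$. The added energy is of order $A^2L$, and $\jj_\infty=A\nabla\psi$. By Corollary \ref{cor}, the vortex moves with a velocity proportional to $A$, of fixed direction. So the drift is present for an excess which is an arbitrarily small multiple of $L$. If $A\to\infty$ slowly enough as $\eps\to0$, then $Ju_\eps(t)\to0$ for every $t>0$, although $J_0=\pi\delta_0$.

The theorem does not predict whether or when a vortex of degree $|d|\ge2$ splits. We do not treat bounded domains, nor the expansion of the energy up to $o(1)$.

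The form of Theorem \ref{main}, including a drift, is modelled on \cite{BOS1,BOS2,BOS3}. We take from \cite{Mi,KMMS1} the evolution formula \eqref{evol}. Hodge decompositions of $\jj$ were used for this flow in \cite{KMMS2}, and quantization through Pohozaev's identity comes from \cite{CM,BOS2,Se}. Three further arguments are needed. A heat equation for the momentum controls the phase at all scales (Section 3). A holomorphic barrier replaces the virial identity (Section 5). Finally, an induction over blow-up limits, combined with a \L ojasiewicz inequality, rules out branching without loss of energy (Section 6).

\section{Evolution formulae for $u_\eps$}

\subsection{Notations}
We write $z\cdot z'=\mathrm{Re}(z\bar z')$, $z^\perp=\ii z$ and $z\times z'=z^\perp\cdot z'$. We drop $\eps$ from $u,e,\jj,J$ and set
\begin{gather*}
q=\tfrac12(|u|^2-1),\qquad V=q^2/\eps^2,\qquad f=(k+\ii)\dt u,\qquad p=\dt u\cdot\nabla u,\\
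S=(\partial_iu\cdot\partial_ju-e\,\delta_{ij})_{ij},\qquad \mu_\eps=\frac eL\,dx,\qquad\sigma_\eps=k^2|\dt u|^2dx\,dt .
\end{gather*}
Further, $K(x)=x^\perp/|x|^2$, $Q(F)=F\otimes F-\frac12|F|^2\mathrm{Id}$ and $\BB_m=B(0,m\sqrt L)$. We denote by $H_a$ the heat kernel at time $a$, and by $\eta_R$ a standard radial mollifier supported in $B(R)$. If $G=\frac1{2\pi}\log|x|$, then $G_R=G-\eta_R*G$ is supported in $\bar B(R)$ and $\|\nabla G_R\|_{L^{4/3}}\le CR^{1/2}$.

We fix an arbitrary $T\ge2$ and work at times $t\le T$. Constants $C$ depend only on $M_0,\delta,T$ unless otherwise indicated, and $\eps$ is small. To \emph{rescale} by $r$ means to consider $u(t_0+r^2t,y+rx)$, keeping $k$ and $L$. The measures $\mu_\eps$, $J$, $\sigma_\eps$ are then simply transported, and the identities below keep their form.

\subsection{Identities and first bounds}
Direct computation gives
\begin{gather}
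\dt e=\dv p-k|\dt u|^2,\qquad \dv\jj=u\times f=k\,u\times\dt u+\dt q,\label{id1}\\
\dv S=f\cdot\nabla u=kp+\dt u\times\nabla u,\qquad \dt\jj=\nabla(u\times\dt u)+2\,\dt u\times\nabla u.\label{id2}
\end{gather}
Hence $\dt J=\curl(\dv S-kp)$, and for test functions $\varphi,\chi$,
\begin{equation}\label{evol}
\frac d{dt}\int(ke\varphi+J\chi)=-\int k^2|\dt u|^2\varphi-\int kp\cdot(\nabla\varphi-\nabla^\perp\chi)+\int S:\nabla\nabla^\perp\chi .
\end{equation}
Note that $\nabla\varphi=\nabla^\perp\chi$ wherever $\varphi-\ii\chi$ is holomorphic.

Let $r_1<r_2$ and $\Lambda=\log(r_2/r_1)$. Let $\psi$ equal $1$ on $B(y,r_1)$, vanish outside $B(y,r_2)$, and be affine in $\log|x-y|$ on the annulus $\mathcal A$ in between. Testing $\dv S=f\cdot\nabla u$ against $(x-y)\psi$ gives Pohozaev's identity
\begin{equation}\label{poh}
2\int V\psi=\frac1\Lambda\int_{\mathcal A}\big(e-|\partial_ru|^2\big)+O\big(r_2\|f\|_{L^2}\|\nabla u\|_{L^2}\big),
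\end{equation}
the norms being taken on $B(y,r_2)$.

Next let $F=c+\sum n_iK(\cdot-x_i)$, with $c$ constant and distinct $x_i$. Since $\dv Q(F)=0$ away from the $x_i$, integration by parts outside small discs gives, for $X$ Lipschitz, compactly supported and constant near each $x_i$,
\begin{equation}\label{force}
\int Q(F):\nabla X=-2\pi\sum_in_i\,X(x_i)\cdot\Big(c+\sum_{j\ne i}n_jK(x_i-x_j)\Big)^\perp .
\end{equation}

\begin{lemme}\label{energy}
For all $x\in\R^2$ and $t\le T+1$,
\[
E_\eps(u(t),B(x,\sqrt L))\le CL,\qquad\sigma_\eps\big([0,T+1]\times B(x,\sqrt L)\big)\le C .
\]
\end{lemme}
\begin{proof}
Let $\omega=e^{-|\cdot-x|/\sqrt L}$. By \eqref{id1} and Young's inequality,
\[
\frac d{dt}\int e\omega+\frac k2\int|\dt u|^2\omega\le\frac1{2kL}\int|\nabla u|^2\omega\le\frac1\delta\int e\omega .
\]
We conclude by \eqref{H} and Gronwall's lemma.
\end{proof}

In particular $q$, and hence $(|u|-2)_+$, is $O(\eps\sqrt L)$ in $L^2(B(x,\sqrt L))$. From \eqref{evol} we also get, for $\chi\in C_c^\infty(\BB_1)$ and $s<t$,
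\begin{equation}\label{crude}
\Big|\int(J(t)-J(s))\chi\Big|\le CL(t-s)\|\nabla^2\chi\|_\infty+C\sqrt{L(t-s)}\,\|\nabla\chi\|_\infty .
\end{equation}

We use the following theorem of Jerrard and Soner \cite{JS}. If $E_\eps(v_\eps,B)\le M|\log\eps|$ on a ball $B$, then $Jv_\eps$ is precompact in $C^{0,1}_c(B)^*$, and every limit has the form $\pi\sum d_i\delta_{a_i}$ with integers $d_i$ and $\pi\sum|d_i|\le M$. This gives the first limit in \eqref{data}. After rescaling, it also gives, uniformly for $t\le T$, $y\in\R^2$, $\eps^{1/2}\le\lambda\le C\sqrt L$ and $\zeta\in C^1_c(B(y,\lambda))$,
\begin{equation}\label{jac}
\Big|\int J\zeta\Big|\le C\|\zeta\|_\infty+o(1)\,\lambda\|\nabla\zeta\|_\infty .
\end{equation}

\section{Some results on the linear momentum}

On each ball of radius $\sqrt L$, $\jj(u^0_\eps)$ is the sum of a term $O(\sqrt L)$ in $L^2$ and a term $O(\eps L)$ in $L^1$. This gives the second limit in \eqref{data}. It also shows that $c_\eps(t,\cdot)=H_{t/k}*\jj(u^0_\eps)$ satisfies
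\begin{equation}\label{ceps}
|c_\eps(t,x)|\le C/\sqrt t\quad(\eps\le t\le T),\qquad c_\eps(t,x)\to c(t),
\end{equation}
the convergence being locally uniform on $(0,\infty)\times\R^2$.

\begin{lemme}\label{average}
For $0<t\le T$ and $\eps^{1/2}\le R\le\sqrt L$, we have $\|\eta_R*(\jj-c_\eps)(t)\|_\infty\le C/R$.
\end{lemme}
\begin{proof}
Set $\mathbf m=\jj+k^{-1}\nabla q$. Using \eqref{id1}, \eqref{id2} and $\Delta=\nabla\dv+\nabla^\perp\curl$, we find
\[
\dt\mathbf m-k^{-1}\Delta\mathbf m=-2k^{-1}\nabla^\perp J+2\dv S-2kp-k^{-2}\nabla\Delta q .
\]
In Duhamel's formula for $\eta_R*\mathbf m(t,x)$, the source at time $s$ is convolved with $\eta_R*H_{(t-s)/k}$. The derivatives of order $n$ of this kernel are bounded by $C\lambda^{-2-n}e^{-|\cdot|/\lambda}$, where $\lambda^2=R^2+(t-s)/k\le CL$. We use a partition of unity at scale $\lambda$, together with Lemma \ref{energy} and \eqref{jac}. The four sources contribute at most
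\[
Ck^{-1}\lambda^{-3},\qquad CL\lambda^{-3},\qquad Ck\sqrt L\,\lambda^{-2}g(s),\qquad Ck^{-2}\eps\sqrt L\,\lambda^{-4}.
\]
Here $g(s)$ is the $L^2$ norm of $\dt u(s)$ with weight $e^{-|\cdot-x|/C\sqrt L}$, so that $\int_0^Tg^2\le CL^2$. Now $|ds|=k\,d(\lambda^2)$. The first two terms therefore integrate to at most $C/R$. By Cauchy--Schwarz, the third gives at most $Ck\sqrt L\cdot L\cdot\sqrt k/R\le C/R$. The last one, as well as the terms $k^{-1}\nabla q$ at times $0$ and $t$, gives at most $C\eps L^{3/2}R^{-2}\le C/R$.
\end{proof}

Set $\ell=\eps^{1/20}$ and $D=\eta_\ell*\dv\jj$.

\begin{lemme}\label{div}
Uniformly for $0\le s<t\le T$ and $B(y,\rho)\subset\BB_3$,
\[
\int_s^t\!\!\int_{B(y,\rho)}|D|^2\le C\sigma_\eps\big([s,t+\eps^{1/2}]\times B(y,\rho+\ell)\big)+o(1).
\]
\end{lemme}
\begin{proof}
By \eqref{id2}, $|\dt D|\le C\ell^{-4}\sqrt L\,\|\dt u\|_{L^2(\BB_4)}$ on $\BB_3$. Hence $D(t)$ differs from its mean over $[t,t+\eps^{1/2}]$ by at most $C\ell^{-4}L^{3/2}\eps^{1/4}=C\eps^{1/20}L^{3/2}$. We compute this mean with \eqref{id1}. The term $\dt q$ contributes $O(\eps^{1/2}\sqrt L)$ in $L^2(\BB_3)$. In the other term, $|k\,u\times\dt u|\le2k|\dt u|+(|u|-2)_+k|\dt u|$. The first part gives the main term. After convolution with $\eta_\ell$, the second is $O(\ell^{-1}\eps\sqrt L)$ in $L^2([0,T+1]\times\BB_3)$.
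\end{proof}

\section{Structure at good times}

We call $t>0$ \emph{good} if $\|\dt u(t)\|_{L^2(\BB_{10})}\le\eps^{-1/100}$. Good times form a closed subset of $(0,T]$, whose complement has measure at most $\eps^{1/100}$ by Lemma \ref{energy}. For a small absolute constant $q_0>0$, fixed in the Appendix, let
\[
Z(t)=\{x\in\overline{\BB_8}:|q(t,x)|\ge q_0\},\qquad\Omega_\rho=\{x\in\BB_4:\dist(x,Z(t))\ge\rho\}.
\]
The next statement is purely elliptic and is proved in the Appendix.

\begin{prop}\label{static}
There is an absolute constant $c_0>0$ such that the following holds at every good time.

\textup{(a)} On $\BB_4$, $|u|\le C$. For $x\in Z$, $\int_{B(x,\eps)}V\ge c_0$ and $E_\eps(u,B(x,\eps^{1/4}))\ge c_0L$.

\textup{(b)} There are at most $C$ distinct points $x_i\in Z$, called cores, and integers $|n_i|\le C$, such that $Z\cap\BB_4\subset\bigcup B(x_i,C\eps)$ and
\[
\Big|\int J\chi-\pi\sum n_i\chi(x_i)\Big|\le C\eps\sqrt L\,\|\nabla\chi\|_\infty\qquad\text{for }\chi\in C_c^\infty(\BB_4).
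\]

\textup{(c)} Let $\jj^*=\sum n_iK(x-x_i)\mathbf 1_{|x-x_i|>\eps}$. There is a field $\tj=\jj^*+h+\varrho$ on $\BB_4$ such that $\mathcal R=V+|e-\frac12|\tj|^2|+|S-Q(\tj)|+|\varrho|^2$ satisfies
\[
\int_{\BB_4}\mathcal R\le C,\qquad\int_{\Omega_\rho}\mathcal R\le C(\eps L/\rho)^2\quad\text{for }\eps\le\rho\le\eps^{1/4}.
\]

\textup{(d)} For $R\le\sqrt L$, $h=\eta_R*\jj+\nabla G_R*\dv\jj+O(1/R)$ uniformly on $\BB_3$.
\end{prop}

We have $\nabla G_R*(\dv\jj-D)=(\nabla G_\ell-\eta_R*\nabla G_\ell)*(u\times f)$, whose $L^4(\BB_2)$ norm is at most $C\ell^{1/2}\eps^{-1/100}$. So (d), Lemma \ref{average} and Young's inequality give, at good times, for $B(y,\rho)\subset\BB_2$ and $\eps^{1/2}\le R\le\sqrt L$,
\begin{equation}\label{h}
\|h-\eta_R*c_\eps\|_{L^4(B(y,\rho))}\le\frac{C\rho^{1/2}}R+CR^{1/2}\|D\|_{L^2(B(y,\rho+R))}+\eps^{1/100}.
\end{equation}

A \emph{scale} is a number $r\in[\eps^{1/1000},1]$. After rescaling by a scale, the bad times have measure at most $\eps^{1/125}$. Their contribution to the time integrals of $S$ or $e$ below is thus $o(1)$.

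\begin{lemme}\label{integrated}
Fix $\theta,\nu\in(0,1]$. For small $\eps$, the following holds for every scale $r$, every $y\in\BB_1$ and $r^2\le s\le t\le s+\theta r^2$. If $X$ is Lipschitz and supported in $B(y,r)$, then
\begin{equation}\label{I1}
\int_s^t\Big|\int S:\nabla X\Big|\le C\theta^{1/3}r^2\|\nabla X\|_\infty .
\end{equation}
If $A\subset B(y,r)$ is at distance at least $\nu r$ from $Z(t')$ for all good $t'\in[s,t)$, then
\begin{equation}\label{I2}
\int_s^t\!\!\int_Ae\le C\nu^{-2}\theta^{1/3}r^2 .
\end{equation}
\end{lemme}
\begin{proof}
Put $\gamma=r^{1/2}\|h\|_{L^4(B(y,2r))}$. By \eqref{h} with $R=\theta^{1/3}r$, \eqref{ceps} and Lemma \ref{div}, the integral of $1+\gamma^2$ over the good times of $[s,t]$ is at most $C\theta^{1/3}r^2$. Since $|\jj^*|\le C/(\nu r)$ on $A$ and $\|h\|_{L^2(B(y,2r))}\le C\gamma$, \eqref{I2} follows from (c).

For \eqref{I1}, let $\|\nabla X\|_\infty=1$. It suffices to show that $|\int S:\nabla X|\le C(1+\gamma^2)$ at good times. Cover the $\eps^{1/4}$-neighbourhood of $Z\cap\BB_4$ by at most $C$ balls of a common radius $O(\eps^{1/4})$, whose doubles are disjoint. Modifying $X$ in the doubled balls, we obtain a field $X'$ which is constant on each ball, with $|X-X'|\le C\eps^{1/4}$ and $|\nabla X'|\le C$. By \eqref{id2},
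\[
\Big|\int S:\nabla(X-X')\Big|\le C\eps^{1/4-1/100}\sqrt L=o(1).
\]
As $\nabla X'$ is supported in $\Omega_{\eps^{1/4}}$ and $\|\jj^*\|_{L^2(\BB_4)}\le C\sqrt L$, (c) allows us to replace $S$ by $Q(\jj^*+h)$, with an error $o(1+\gamma)$. The terms containing $h$ are $O(\gamma+\gamma^2)$, because $\|\jj^*\|_{L^{4/3}(B(y,2r))}\le Cr^{1/2}$. Finally, symmetrizing \eqref{force} as in \cite{Sch},
\[
\int Q(\jj^*):\nabla X'=\pi\sum_{i\ne j}n_in_j\frac{(X'(x_i)-X'(x_j))\cdot(x_i-x_j)}{|x_i-x_j|^2}=O(1).\qedhere
\]
\end{proof}

We also record how degrees are conserved. Rescale by a scale, and fix a test function $\chi$ and a time interval, of length at least $\eps^{1/200}$. By \eqref{crude} and (b), at each time of the interval
\begin{equation}\label{deg}
\int J\chi=\pi\sum n_i\chi(x_i)+o(1),
\end{equation}
with the cores of a nearby good time of the interval. If $\chi$ takes only the values $0$ and $1$ on $Z(t)$ at all these good times, the continuous function $t\mapsto\int J\chi$ stays within $o(1)$ of $\pi\mathbb Z$. It is therefore constant up to $o(1)$.

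\section{Convergence to H\"older vortex paths}

\subsection{Confinement}

\begin{prop}\label{confine}
There is $\kappa\in(0,1)$, depending only on $M_0,\delta,T$, with the following property for small $\eps$. Let $r$ be a scale, $y\in\BB_{1/2}$ and $r^2\le s\le T-\kappa r^2$. Assume that $E_\eps(u(s),B(y,2r))\le c_0L/2$. Then $Z(t)\cap\bar B(y,r)=\emptyset$ for all good $t\in[s,s+\kappa r^2]$, and
\[
E_\eps\big(u(s+\kappa r^2),B(y,r/2)\big)\le c_0L/600 .
\]
\end{prop}
\begin{proof}
Rescale so that $y=0$ and $r=1$. Suppose that there is a first good time $t\in[s,s+\kappa]$ at which $Z(t)$ contains a point $z_0\in\bar B(1)$. After a rotation, $z_0\in[0,1]$. For small $\nu>0$, put $\Lambda=\log(1/\nu)$ and
\[
\Phi(z)=w^2\log\frac1{1-w},\qquad w=\frac{1-2\nu}z,\qquad|z|\ge1-\nu .
\]
Here $|w|\le1-\nu$, and $\Phi+\log|1-w|$ is bounded by an absolute constant. Let $\zeta$ be a cut-off equal to $0$ on $B(1-\nu)$ and to $1$ outside $B(1-\nu/2)$. Define
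\[
\varphi=\zeta\,\mathrm{Re}\,\Phi+(1-\zeta)\Lambda,\qquad\chi=-\zeta\,\mathrm{Im}\,\Phi,
\]
and truncate both functions smoothly between $|z|=\sqrt L/4$ and $|z|=\sqrt L/2$. With constants independent of $\nu$, we have
\[
-C\le\varphi\le\Lambda+C,\qquad\varphi(z_0)\ge\Lambda-C,\qquad|\chi|\le C,
\]
and for $|z|\ge2$ the derivatives of order $n\le2$ of $\varphi,\chi$ are bounded by $C|z|^{-3-n}$.

We integrate \eqref{evol} over $[s,t]$. By Proposition \ref{static}(a) and the hypothesis,
\[
\int ke(t)\varphi\ge\delta c_0\Lambda-C,\qquad\int ke(s)\varphi\le\tfrac12\delta c_0\Lambda+C .
\]
By \eqref{jac} and a partition of unity on unit balls, $|\int J\chi|\le C+o(1)$ at both times. The same partition and \eqref{I1} bound the term containing $S$ by $C_\nu\kappa^{1/3}$. The dissipation term is at most $C$, since $\varphi\ge-C$.

The field $\nabla\varphi-\nabla^\perp\chi$ vanishes except in $B(1-\nu/2)$ and in the truncation zone. By Cauchy--Schwarz, \eqref{I2} and the minimality of $t$, the first region contributes at most $C_\nu\kappa^{1/6}$. The second contributes $O(L^{-3/2})$. Altogether
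\[
\tfrac12\delta c_0\Lambda\le C+C_\nu\kappa^{1/6}+o(1).
\]
This is absurd if we choose first $\nu$, then $\kappa$, small enough.

We may now apply \eqref{I2} on $[s,s+\kappa]$ with $A=B(3/4)$. At some time of this interval, $\int_Ae\le C\kappa^{-2/3}$. From then on we use \eqref{evol} with $\chi=0$ and a cut-off $\varphi$ between $B(1/2)$ and $A$. It gives $E_\eps(u(s+\kappa),B(1/2))\le C\kappa^{-2/3}+C\kappa^{1/6}L$, and it remains to decrease $\kappa$.
\end{proof}

\begin{lemme}\label{initial}
Along a subsequence, there is a finite set $Y$ such that, within any fixed bounded set, $Z(t)\subset Y+\bar B(C\sqrt t+o(1))$ uniformly for good $t\in[L^{-3},1]$.
\end{lemme}
\begin{proof}
Let $s_m=(1+\kappa)^mL^{-3}$ and $r_m=\sqrt{s_m}$. Let $Y_m$ be the set of $y$ such that $E_\eps(u(s_m),B(y,2r_m))>c_0L/2$. The ball $B(y,4r_m)$ is covered by $289$ balls of radius $r_m/2$ centred in it. So Proposition \ref{confine} gives, in $\BB_{1/4}$ and while $s_m\le1$,
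\[
Y_{m+1}\subset Y_m+\bar B(4r_m),\qquad Z(t)\subset Y_m\quad\text{for good }t\in[s_m,s_{m+1}].
\]
Now $\sum_{i<m}r_i\le Cr_m$. By Lemma \ref{energy}, $Y_0\cap\BB_{1/2}$ is covered by at most $C$ balls of radius $4r_0$. We take for $Y$ the set of finite limits of their centres.
\end{proof}

\subsection{Frames and quantization}
A \emph{frame} is a sequence of rescalings $(t_\eps,y_\eps,r_\eps)$, along a subsequence of $\eps$, of one of two kinds. The \emph{main frame} is $(0,0,1)$, with time interval $I=(0,\infty)$. In a \emph{zoom}, $(t_\eps,y_\eps)$ is bounded, $r_\eps^2/t_\eps\to0$ and $r_\eps=\eps^{o(1)}$; we then put $I=\R$ and, by convention, $c=0$. In a frame, $\mu_\eps,J,\sigma_\eps,Z$ denote the rescaled objects.

A time is \emph{regular} for the frame if, in the original variables,
\[
L^{-1}\|\dt u\|_{L^2(\BB_{10})}+\|D\|_{L^2(\BB_3)}\le L^{1/4}/r_\eps .
\]
Regular times are good. By Lemmas \ref{energy} and \ref{div}, the other times have rescaled measure $O(L^{-1/2})$.

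\begin{lemme}\label{quant}
In a frame, consider regular times converging in $I$. Along a subsequence, at these times,
\[
\mu_\eps\to\pi\sum_aN(a)\delta_a,\qquad J\to\pi\sum_ad(a)\delta_a,
\]
where $a$ runs over the finite limits of cores, and $N(a)\ge1$ and $d(a)$ are integers. If the cores tending to $a$ lie within $\eps^b$ of each other for some $b>0$, then $N(a)=d(a)^2$.
\end{lemme}
\begin{proof}
We may assume that each rescaled core converges or tends to infinity. The claim on $J$ follows from Proposition \ref{static}(b).

Take a fixed rescaled ball whose closure contains no limit of cores, except possibly its centre $a$. Let $B_\eps$ be the corresponding ball in the original variables, in which we now work. By \eqref{h} with $R=r_\eps$, $\|h\|_{L^2(B_\eps)}=O(L^{1/4})$. Hence
\[
E_\eps(u,B_\eps)=\frac12\int_{B_\eps}|\jj^*|^2+o(L)=\pi\sum_{i,j}n_in_j\log\frac{r_\eps}{|x_i-x_j|+\eps}+o(L),
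\]
the sum being over the cores tending to $a$. If there are none, the energy is $o(L)$. Otherwise, we may assume that $\log(|x_i-x_j|+\eps)/\log\eps\to\alpha_{ij}\in[0,1]$. For $s\in(0,1)$, the relation $\alpha_{ij}>s$ is an equivalence. For a class $A$, put $n_A=\sum_{i\in A}n_i$. Then
\[
\lim\frac{E_\eps(u,B_\eps)}L=\pi\sum_{i,j}n_in_j\alpha_{ij}=\pi\int_0^1\sum_An_A^2\,ds .
\]

Let $[s,s']\subset(0,1)$ contain no $\alpha_{ij}$. Apply \eqref{poh} around a core $x_i$ of a class $A$, with radii $\eps^{s'}$ and $\eps^s$. The error term tends to $0$, since $\|f\|_{L^2}\le\eps^{-o(1)}$. On the annulus, $\tj-n_AK(\cdot-x_i)$ is $o(\sqrt L)$ in $L^2$. By Proposition \ref{static}(c), the right-hand side of \eqref{poh} thus tends to $\pi n_A^2$.

We sum over the classes. By (c) with $\rho=\eps^{s''}$, $s''$ close to $1$, the integral of $V$ outside the inner discs tends to $0$. Therefore
\[
\pi\sum_An_A^2=2\lim\int_{B_\eps}V .
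\]
So the integer $\sum_An_A^2$ is the same for almost all $s$. It equals $N(a)$, and it is positive by (a). Under the last hypothesis there is a single class for $s<b$.
\end{proof}

\subsection{Limit flows}
We call $s<t$ in $I$ \emph{close} if $t-s\le\kappa\min(1,s)/4$ in the main frame. In a zoom, all pairs are close.

\begin{prop}\label{flow}
Along a subsequence of any frame, there is a locally finite set $\Sigma\subset I$ and, for $t\in I\setminus\Sigma$, a finite set $Z_t$ and measures
\[
\mu_t=\pi\sum_{a\in Z_t}N(a)\delta_a,\qquad J_t=\pi\sum_{a\in Z_t}d(a)\delta_a,
\]
with integers $N(a)\geq1$ and $d(a)$, and with total variations at most $C$, such that the following holds.

\textup{(i)} $\Sigma$ is the projection on $I$ of the support of $\lim\sigma_\eps$. The mass $\mu_t(\R^2)$ drops at each point of $\Sigma$ and is locally constant elsewhere.

\textup{(ii)} $\mu_\eps(t)\to\mu_t$ and $J(t)\to J_t$ locally uniformly in $t\in I\setminus\Sigma$. Along good times tending to $t\notin\Sigma$, the limit points of $Z$ belong to $Z_t$. Along regular times, they are exactly the points of $Z_t$.

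\textup{(iii)} If $s<t$ are close and not in $\Sigma$, then $Z_t\subset\mathcal T_{s,t}:=Z_s+\bar B(C\sqrt{t-s})$. The measures $J_s$ and $J_t$ give the same mass to each component of $\mathcal T_{s,t}$. So do $\mu_s$ and $\mu_t$ if $[s,t]\cap\Sigma=\emptyset$.

\textup{(iv)} Call $a\in Z_{t_0}$ \emph{simple} if, for $t$ near $t_0$, $Z_t$ has exactly one point $a(t)$ near $a$. Then $a(t)$ is $C^1$ and
\[
(\delta N(a)+\ii d(a))\,\dot a=-2\ii\,d(a)\Big(c+\sum_{b\in Z_t\setminus\{a\}}d(b)K(a-b)\Big).
\]
\end{prop}
\begin{proof}
Extract a limit $\sigma$ of $\sigma_\eps$. It is finite on $I'\times\R^2$ for compact $I'\subset I$. Choose a countable dense set $I_*\subset I$ of times with $\sigma(\{t\}\times\R^2)=0$. For $t\in I_*$ choose regular times $t^\eps\to t$. Lemma \ref{quant} and a diagonal extraction define $\mu_t,J_t,Z_t$ for $t\in I_*$.

Let $s<t$ in $I_*$ be close. We apply Proposition \ref{confine} at time $s^\eps$, with rescaled radius $\sqrt{2(t-s)/\kappa}$. It shows that at the good times of $[s^\eps,t^\eps]$ the set $Z$ accumulates only on $\mathcal T_{s,t}$. The components of this set have diameter $O(\sqrt{t-s})$.

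\emph{Singular times.} Use \eqref{evol} on $[s^\eps,t^\eps]$ with $\chi=0$ and $\varphi=\varphi_0(x/R)$. Here $\varphi_0$ is a cut-off between $B(1)$ and $B(2)$, and $R$ is large. By \eqref{I2}, the space-time integral of $e$ over $\mathcal A_R=\{R\le|x|\le2R\}$ is at most $C_{s,t}R^2$ for small $\eps$. So in the limit the term containing $p$ is at most $C_{s,t}\,\sigma([s,t]\times\mathcal A_R)^{1/2}$, which tends to $0$ as $R\to\infty$. Thus
\[
\sigma([s,t]\times\R^2)=\delta\big(\mu_s(\R^2)-\mu_t(\R^2)\big)\in\pi\delta\,\mathbb N .
\]
The time marginal of $\sigma$ is therefore a locally finite sum of atoms. These form $\Sigma$.

\emph{Other times.} Suppose that $[s,t]\cap\Sigma=\emptyset$, and let $\varphi$ be locally constant near $\mathcal T_{s,t}$. By \eqref{evol} and \eqref{I2}, $\int\varphi\,d\mu_\eps$ varies by $o(1)$ on $[s^\eps,t^\eps]$. Hence any limit of $\mu_\eps$, along times tending to some $t_0\in(s,t)$, is carried by $\mathcal T_{s,t}$ and gives each component the same mass as $\mu_s$. By \eqref{deg} the same holds for $J$, even if $[s,t]$ meets $\Sigma$. Letting $s,t\to t_0$, we see that the limits are unique and have the required form. This proves (i) and the convergence in (ii). The rest of (ii) follows from Proposition \ref{static}(a) and Lemma \ref{quant}. The same arguments, now started from any $s\notin\Sigma$, give (iii).

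\emph{Motion law.} On a compact interval disjoint from $\Sigma$, Lemma \ref{div} shows that the rescaled $D$ tends to $0$ in $L^2_{\rm loc}$. Use \eqref{h} with a large fixed rescaled radius $R$, and \eqref{ceps}. Letting $\eps\to0$ and then $R\to\infty$, we find that the rescaled $h$ tends to $c$ in $L^2_tL^4_{\rm loc}$ on the good times. By Proposition \ref{static}, away from the sets $Z_t$,
\[
S\to Q\Big(c+\sum_{b\in Z_t}d(b)K(\cdot-b)\Big)\quad\text{in }L^1_{\rm loc}\text{ of space-time}.
\]
Let $\xi\in\R^2$. Take $\varphi,\chi$ supported in a small ball around $a$, with $\nabla\varphi=\nabla^\perp\chi=\xi$ near $a$. The first two terms on the right of \eqref{evol} vanish in the limit, by (i) and \eqref{I2}. The limit of the third is given by \eqref{force}. The left-hand side tends to $\pi\frac d{dt}\,\xi\cdot(\delta N(a)a+d(a)a^\perp)$. This is (iv), whose right-hand side is continuous in $t$ by (iii).
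\end{proof}

\section{Proof of Theorem \ref{main}}

\begin{prop}\label{key}
In every frame and at every $t\notin\Sigma$, each $a\in Z_t$ is simple and satisfies $N(a)=d(a)^2$.
\end{prop}

We argue by induction on $N(a)$, for all frames at once. Until the end of this proof we fix $N\ge1$ and assume the statement for points with $N(a)<N$.

A \emph{cluster} is a family of $m\ge2$ distinct continuous paths $a_i(t)\in Z_t$ with $\sum N(a_i)\le N$, defined on an open interval $I_0$ disjoint from $\Sigma$. By the induction hypothesis, $N(a_i)=d_i^2\neq0$, where $d_i=d(a_i)$. We denote by $\rho(t)$ the diameter of the cluster and by $W$ its own interaction energy. We set
\[
d=\sum d_i,\qquad\Gamma=\sum_{i\ne j}d_id_j=d^2-\sum d_i^2,\qquad m_i=d_i(\delta d_i+\ii).
\]
By Proposition \ref{flow}(iv),
\begin{equation}\label{cluster}
\pi m_i\dot a_i=-\nabla_{a_i}W+\pi d_iF(t,a_i),\qquad F=-2\ii\Big(c+\sum_bd(b)K(\cdot-b)\Big),
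\end{equation}
where $b$ runs over the other points of $Z_t$. We have $\mathrm{Re}(1/m_i)>0$ and $\sum(a_i-a_1)\cdot\nabla_{a_i}W=-\pi\Gamma$. Hence
\begin{equation}\label{lyap}
\dot W\le-C^{-1}|\nabla W|^2+C\max_i|F(t,a_i)|^2,\qquad\rho\,|\nabla W|\ge|\Gamma|/C .
\end{equation}

\begin{lemme}\label{shape}
Let $t^n\in I_0$ be a sequence, bounded if the frame is the main one. Assume that at these times $\rho$ is bounded, $\rho^2=O(\dist(t^n,\partial I_0))$, and the other points of $Z_{t^n}$ are at distance at least $\rho$ from the cluster. Then $W+\pi\Gamma\log\rho$ is bounded along $t^n$.
\end{lemme}
\begin{proof}
It suffices to treat subsequences along which all ratios of mutual distances converge in $[0,\infty]$. Call a proper subset $A$ of the cluster, with at least two elements, a \emph{group} if $\diam A\ll\dist(A,A^c)$. Let $\Gamma_A=\sum_{i\ne j\in A}d_id_j$. The groups and the whole cluster form a tree, and $|a_i-a_j|$ is comparable to the diameter of the smallest node containing both points. So
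\[
W=-\pi\sum_{A\text{ node}}\Big(\Gamma_A-\sum_{A'\text{ child of }A}\Gamma_{A'}\Big)\log\diam A+O(1),
\]
and it is enough to show that $\Gamma_A=0$ for every group $A$.

Rescale the limit flow around time $t^n$ and a point of $A$, by the factor $\lambda_n=(\diam A\cdot\dist(A,A^c))^{1/2}$. Then $\lambda_n\to0$ and $\lambda_n^2\ll\dist(t^n,\partial I_0)$. Choose $\eps(n)$ tending to $0$ fast enough, and compose this rescaling with that of the frame at $\eps(n)$. By Proposition \ref{flow}(i) and (ii), we obtain a zoom with $\Sigma=\emptyset$. At time $0$ it has a single point $a$, with $N(a)=\sum_Ad_i^2<N$ and $d(a)=\sum_Ad_i$. The induction hypothesis gives $\Gamma_A=0$.
\end{proof}

\begin{lemme}\label{collapse}
Assume that the cluster shrinks to a point as $t$ tends to a finite endpoint $t_0$ of $I_0$, and that the other points of $Z_t$ stay away from this point. If $t_0$ is the right endpoint, then $\Gamma<0$. If it is the left endpoint, then $\Gamma>0$, except that we only claim $\Gamma\ge0$ for $t_0=0$ in the main frame.
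\end{lemme}
\begin{proof}
By Proposition \ref{flow}(iii), the paths are $\frac12$-H\"older up to $t_0$. (For $t_0=0$ in the main frame, sum over a geometric sequence of times.) Hence $\rho^2\le C|t-t_0|$, and Lemma \ref{shape} gives
\[
W=-\pi\Gamma\log\rho+O(1)\qquad\text{as }t\to t_0 .
\]
Moreover $\rho F\to0$, also in the exceptional case since $\sqrt t\,c(t)\to0$. If $\Gamma\ne0$, \eqref{lyap} shows that $W$ is decreasing near $t_0$. This forces the stated sign of $\Gamma$.

It remains to exclude $\Gamma=0$, outside the exceptional case. Constants may now depend on the cluster. Near the collision, $F$ is bounded and Lipschitz in $x$, and it is $\frac12$-H\"older in $t$ by Proposition \ref{flow}(iii). The function $W$ is bounded and $W-Ct$ is nonincreasing, so $W$ has a limit $W_0$ at $t_0$.

We use the \L ojasiewicz inequality in the form of \cite{KP}, see also \cite{Ku}. If $P$ is a differentiable semialgebraic function on a bounded open semialgebraic set, there is $\vartheta\in(0,1)$ such that $|P|^\vartheta\le C|\nabla P|$ wherever $|P|$ is small enough. Apply it to the rational function $e^{2W/\pi}-e^{2W_0/\pi}$, on the set of configurations of distinct points in $B(3)$. Since $\Gamma=0$, $W$ is invariant under translations and dilations. So for every configuration $a$ with $|W(a)-W_0|$ small,
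\begin{equation}\label{loj}
|W(a)-W_0|^\vartheta\le C\diam(a)\,|\nabla W(a)| .
\end{equation}

There are intervals $[s,s']$, arbitrarily near $t_0$, on which $\rho_0\le\rho\le2\rho_0$ and $|\rho(s)-\rho(s')|=\rho_0$, with $\rho_0\to0$. On such an interval, let $F_0(t)$ be a mollification of $F(t,a_1(t))$ at time scale $\rho_0^2$. Then $F(t,a_i)=F_0+O(\rho_0)$ and $|\dot F_0|\le C/\rho_0$. We absorb this force by a conformal change of variables. Put
\[
v=\frac{F_0}{\delta d+\ii},\qquad w=\frac{\delta\bar v}2,\qquad b_i=a_i-a_1,\qquad\tilde a_i=a_i+wb_i^2,
\]
and $g_i=(\nabla_{a_i}W)(\tilde a)$. Since $\tilde a_i-\tilde a_j=(a_i-a_j)(1+w(b_i+b_j))$, we have
\[
\frac{1+2wb_i}{\tilde a_i-\tilde a_j}=\frac1{a_i-a_j}+w+O(\rho_0).
\]
As $\overline{\nabla_{a_i}W}=-2\pi d_i\sum_{j\ne i}d_j/(a_i-a_j)$, it follows that
\[
\nabla_{a_i}W(a)=(1+O(\rho_0))\,g_i+\pi\delta d_i(d-d_i)v+O(\rho_0).
\]
On the other hand, $d_iF_0-m_iv=\delta d_i(d-d_i)v$. The two terms of order one therefore cancel in \eqref{cluster}. Both $\dot a_i-v$ and $\dot{\tilde a}_i-v$ are thus equal to
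\[
-\frac{g_i}{\pi m_i}+O(\rho_0|g|+\rho_0).
\]
Set $\omega(t)=W(\tilde a(t))-W_0$. Then $\omega=W(a)-W_0+O(\rho_0)$ is uniformly small on $[s,s']$. Using $\sum g_i=0$ and \eqref{loj}, we get
\[
\dot\omega\le-C^{-1}|g|^2+C\rho_0^2,\qquad|\dot\rho|\le C(|g|+\rho_0),\qquad|\omega|^\vartheta\le C\rho_0|g| .
\]
Let $\Psi(x)=\int_0^x(|\xi|^\vartheta+\rho_0^2)^{-1}d\xi$, so that $|\Psi(x)|\le C|x|^{1-\vartheta}$. Then
\[
\frac d{dt}\Psi(\omega)\le-\frac{|g|^2}{C\rho_0(|g|+\rho_0)}+C\le-\frac{|g|}{C\rho_0}+C .
\]
Consequently
\[
1\le\int_s^{s'}\frac{|\dot\rho|}{\rho_0}\le C\sup_{[s,s']}|\omega|^{1-\vartheta}+C(s'-s).
\]
The right-hand side tends to $0$ as the interval approaches $t_0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Let $a\in Z_{t_0}$ with $N(a)=N$. Put $d=d(a)$ and $\Gamma=d^2-N$. By Proposition \ref{flow}(iii), there are a ball $B$ centred at $a$ and an open interval $I_1\ni t_0$, disjoint from $\Sigma$, with the following property. For $t\in I_1$, the points of $Z_t\cap2B$ lie in $\frac12B$, and have total mass $\pi N$ and total degree $d$.

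The times of $I_1$ at which there are at least two such points form an open set $U$, and $t_0\notin U$. On each component of $U$ these points form a cluster with the above $\Gamma$. It shrinks to a point at any endpoint lying in $I_1$. If $\Gamma=0$, Lemma \ref{collapse} gives $U=\emptyset$, and we are done.

Suppose that $\Gamma\ne0$. By Lemma \ref{collapse}, $U$ lies on one side of $t_0$. So there is a compact interval $I_2\subset I_1$, with an interior point $t_*$, on which $Z_t\cap B$ is a single point. We derive a contradiction in three steps, working in the variables of the frame.

\emph{Step 1: choice of a zoom.} For good $t\in I_2$, let $\rho_\eps(t)=\diam(Z(t)\cap B)$. By Proposition \ref{flow}(ii), $\rho_\eps\to0$ uniformly. Take regular times $t^\eps\to t_*$. Since $N\ne d^2$, Lemma \ref{quant} gives $\rho_\eps(t^\eps)=\eps^{o(1)}$.

Choose a good time $s_\eps\in I_2$ at which $\rho_\eps(t)-|t-t^\eps|$ is within $\rho_\eps(t^\eps)/2$ of its supremum. Put $\lambda_\eps=\rho_\eps(s_\eps)$. Then $\lambda_\eps\ge\rho_\eps(t^\eps)/2$, $s_\eps\to t_*$, and
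\begin{equation}\label{pick}
\rho_\eps(t)\le2\lambda_\eps+|t-s_\eps|\qquad\text{for all good }t\in I_2 .
\end{equation}
Pick $z_\eps\in Z(s_\eps)\cap B$. Rescaling further by $(s_\eps,z_\eps,\lambda_\eps)$ defines a zoom with $\Sigma=\emptyset$. Let $Z'_t$ be its limit sets. By Proposition \ref{flow}(ii) and \eqref{pick}, $Z'_0$ contains the origin and at least one other point, and $\diam Z'_t\le2$ for all $t\in\R$. By Proposition \ref{static}(b), the total degree is $d$. Let $\pi N'$ be the total mass.

\emph{Step 2: $N'=N$.} Let $\varphi$ be a radially nonincreasing cut-off between $B(1)$ and $B(2)$. The function
\[
M_\eps(\lambda)=\frac1\pi\int\varphi\Big(\frac{x-z_\eps}\lambda\Big)d\mu_\eps(s_\eps)
\]
is continuous and nondecreasing. We have $M_\eps(A\lambda_\eps)\to N'$ for each $A\ge2$, and $M_\eps(\lambda)\to N$ for each small fixed $\lambda$. If $N'\ne N$, there are therefore $\lambda_\eps'$ with $\lambda_\eps\ll\lambda_\eps'\ll1$ and $M_\eps(\lambda'_\eps)=N'+\frac12$.

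The zoom $(s_\eps,z_\eps,\lambda_\eps')$ again has $\Sigma=\emptyset$. By \eqref{pick} its limit set is a single point at each time, and this point is the origin at time $0$. So $M_\eps(\lambda'_\eps)$ tends to an integer along a subsequence, which is absurd.

\emph{Step 3: conclusion.} Let $(t_-,t_+)\ni0$ be the maximal interval on which $Z'_t$ has at least two points. There $Z_t'$ is a cluster with the same $\Gamma\ne0$, with $\rho\le2$ and $F=0$. It shrinks to a point at any finite endpoint. By \eqref{lyap}, $\dot W\le-1/C$.

If $\Gamma<0$, Lemma \ref{collapse} gives $t_-=-\infty$, so $W\to+\infty$ as $t\to-\infty$. But Lemma \ref{shape} gives $W=\pi|\Gamma|\log\rho+O(1)$, which is bounded above. If $\Gamma>0$, then $t_+=+\infty$ and $W\to-\infty$, whereas $W=-\pi\Gamma\log\rho+O(1)$ is bounded below. Both cases are impossible, and the induction is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
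We apply Propositions \ref{flow} and \ref{key} in the main frame. The integer $\mu_t(\R^2)/\pi$ is bounded for $t\le1$ and drops at each point of $\Sigma$. So $\Sigma$ is a finite set $\{\tau_1,\dots,\tau_n\}$. Between these times all points are simple, and they describe paths with constant degrees $d_i$ and masses $\pi d_i^2$. This gives (i) and \eqref{ODE}, since $-\ii K(z)=z/|z|^2$. The H\"older bound follows from Proposition \ref{flow}(iii).

The same assertion, with $s<\tau_m<t$, shows that the degree is conserved at each point $(\tau_m,a)$. Lemma \ref{collapse} now holds for every $N$, and it gives the inequalities in (iii) when at least two paths are involved. With at most one path they are equalities.

By \eqref{crude}, $J(t)\to J_0$ uniformly for $t\le L^{-3}$. Lemma \ref{initial} and \eqref{deg} then show that all paths start from $Y$, that $J_0$ is carried by $Y$, and that the total degree leaving $a$ is $J_0(\{a\})/\pi$. Lemma \ref{collapse} gives the inequality in (iv).

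At the good times within $\tau$ of some $\tau_m$, $m\ge0$ (and larger than $L^{-3}$), the cores in any bounded set lie within $C\sqrt\tau+o(1)$ of a fixed finite set. Their total degree near each of its points is fixed. By \eqref{deg}, the convergence of the Jacobians is therefore uniform across $\tau_m$.

Finally, $\sum d_i^2\le\sum(d_i^0)^2$ on $(0,\tau_1)$. This sum drops at each $\tau_m$, $m\geq 1$, and it keeps the parity of the conserved quantity $\sum d_i$. Hence $n\le\frac12\sum(d_i^0)^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By (iii) and (iv), all degrees remain $\pm1$ as long as the collisions have total degree $0$ or $\pm1$, and the outcome of each such collision is determined. Since $c\in L^1_{\rm loc}([0,\infty))$, solutions of \eqref{ODE} are unique between collisions. So the limit does not depend on the subsequence. If $m\ge2$ unit vortices collide with total degree $d$, then $d^2<m$ and $d\equiv m$ modulo $2$. Thus $|d|\ge2$ requires $m\ge6$.
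\end{proof}

\appendix
\section{Proof of Proposition \ref{static}}

We only use Lemma \ref{energy} and the equation $\Delta u+\eps^{-2}u(1-|u|^2)=f$, where $\|f\|_{L^2(\BB_{10})}\le2\eps^{-1/100}$.

\medskip\noindent\textbf{Step 1. Bounds at scale $\eps$.}
For $x\in\BB_9$, the map $v=u(x+\eps\,\cdot)$ solves $\Delta v+v(1-|v|^2)=g$ with $\|g\|_{L^2(B(3))}\le1$. Let $-\Delta\psi=|g|$ in $B(3)$, with $\psi=0$ on the boundary. Then $0\le\psi\le C$. By Kato's inequality, $z=(|v|-\psi-2)_+$ satisfies $\Delta z\ge\frac34z^3$. The Keller--Osserman bound gives $|v|\le C$ on $B(2)$. Hence $\|v\|_{H^2(B(1))}\le C$, with absolute constants. In particular $|u|\le C$ and $\int_{B(x,\eps)}|\nabla u|^4\le C\eps^{-2}$. By H\"older continuity, $\int_{B(x,\eps)}V\ge c_0(q_0)>0$ if $x\in Z$.

\medskip\noindent\textbf{Step 2. The cores.}
We follow the method of \cite{BBH}. Identity \eqref{poh}, with radii $\eps$ and $\eps^{1/4}$, completes the proof of (a). So $Z$ is covered by at most $C$ balls of radius $2\eps^{1/4}$ centred in $Z$. By \eqref{poh} with radii $4\eps^{1/4}$ and $\eps^{1/8}$, the integral of $V$ over the $\eps^{1/4}$-neighbourhood of $Z$ is at most $C$. Thus $Z$ is covered by at most $C$ balls of radius $2\eps$ centred in $Z$. Merging them, we get $Z\subset\bigcup B(x_i,\lambda\eps)$ with $x_i\in Z$, $2\le\lambda\le C$ and $|x_i-x_j|\ge4\lambda\eps$. We keep the points $x_i\in\BB_7$, and let $n_i$ be the degree of $u$ on $\partial B(x_i,\lambda\eps)$.

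Let $\tj=\Theta(|u|^2)\jj$, where $\Theta$ is smooth and $\Theta(s)=1/s$ for $s\ge\frac12$. We take $q_0<\frac14$. Outside $Z$ we have locally $u=|u|e^{\ii\phi}$ and $\tj=\nabla\phi$. Everywhere, $|\curl\tj|\le C|\nabla u|^2$. So on $\BB_6$, $\curl\tj=\sum\omega_i$, where $\omega_i$ is supported in $B(x_i,\lambda\eps)$ and
\begin{equation}\label{omega}
\int\omega_i=2\pi n_i,\qquad\|\omega_i\|_{L^2}\le C/\eps,\qquad\|\omega_i\|_{L^1}\le C .
\end{equation}
Moreover $|\tj-\jj|\le C|q||\nabla u|$.

\medskip\noindent\textbf{Step 3. The modulus.}
Let $\mathcal R_0=V+|\nabla|u||^2+|q||\nabla u|^2$. Considering separately $Z$ and its complement, we see that
\begin{equation}\label{point}
\big|e-\tfrac12|\tj|^2\big|+|S-Q(\tj)|+|\tj-\jj|^2\le C\mathcal R_0 .
\end{equation}
We claim that, for $\eps/2\le\rho\le\eps^{1/4}$,
\begin{equation}\label{R0}
\int_{\BB_6\cap\{\dist(\cdot,Z)\ge\rho\}}\mathcal R_0\le C(\eps L/\rho)^2,\qquad\int_{\BB_4}\mathcal R_0\le C .
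\end{equation}
From $\Delta q=|\nabla u|^2+2\eps^{-2}|u|^2q+u\cdot f$ we obtain, for any cut-off $\zeta$,
\begin{equation}\label{mod}
\int\zeta^2\big(|\nabla q|^2+2|u|^2V\big)=-\int\zeta^2q\,(|\nabla u|^2+u\cdot f)-2\int q\,\zeta\nabla\zeta\cdot\nabla q .
\end{equation}
Outside $Z$, $\dv(|u|^2\nabla\phi)=u\times f$ with $||u|^2-1|\le2q_0$. We fix $q_0$ so small that the interior $W^{1,4}$ estimate for the Laplacian extends to this equation by perturbation. On a ball $B$ of radius $\rho/8$ whose double avoids $Z$, it reads
\[
\|\nabla\phi\|^2_{L^4(B)}\le C\rho^{-1}\big(\|\nabla\phi\|^2_{L^2(2B)}+\rho^2\|f\|^2_{L^2(2B)}\big).
\]
Let $\zeta\in C_c^\infty(\BB_7)$ equal $1$ on the first set in \eqref{R0} and vanish within $\rho/2$ of $Z$, with $|\nabla\zeta|\le C/\rho$. Summing over a covering of its support gives $\int\zeta^2|\nabla\phi|^4\le CL^2/\rho^2$.

In \eqref{mod}, the term $q|\nabla|u||^2$ is absorbed by the left-hand side, since $q_0$ is small. For the other terms we use $q^2=\eps^2V$ and Young's inequality. This yields
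\[
\int\zeta^2\mathcal R_0\le C\eps^2\int\big(\zeta^2|\nabla\phi|^4+\zeta^2|f|^2+|\nabla\zeta|^2V\big)\le C(\eps L/\rho)^2,
\]
which is the first bound.

With $\rho=\eps^{1/4}$ and Step 2, it follows that $\int_{\BB_6}V\le C$. Hence $\|\Delta u\|_{L^2(\BB_6)}\le C/\eps$. Since $u$ is bounded, the Gagliardo--Nirenberg inequality gives $\|\nabla u\|^2_{L^4(\BB_5)}\le C/\eps$. So $\int_{\BB_5}|q||\nabla u|^2\le C$, and \eqref{mod} gives $\int_{\BB_4}|\nabla q|^2\le C$. This proves \eqref{R0}.

\medskip\noindent\textbf{Step 4. Hodge decomposition.}
Let $F=\mathbf 1_{\BB_4}(\tj-\jj)$. Then $\|F\|_{L^2}\le C$ and $\|F\|_{L^1}\le C\eps\sqrt L$. Together with \eqref{omega}, this gives (b). Let $\mathbb QF=\nabla G*\dv F$ be the orthogonal projection of $F$ on gradient fields, and define
\[
h=\tj-\sum\nabla^\perp G*\omega_i-\mathbb QF,\qquad\varrho=\mathbb QF+\sum\nabla^\perp G*\omega_i-\jj^* .
\]
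By \eqref{omega}, $\nabla^\perp G*\omega_i$ is bounded in $L^2(B(x_i,2\lambda\eps))$. Outside this ball it equals $n_iK(x-x_i)+O(\eps|x-x_i|^{-2})$. The kernel of $\mathbb Q$ is $O(|x|^{-2})$ away from the origin, so
\[
\|\mathbb QF\|_{L^2(\Omega_\rho)}\le\|F\|_{L^2(\Omega_{\rho/2})}+C\rho^{-1}\|F\|_{L^1}\le C\eps L/\rho .
\]
Thus $\|\varrho\|_{L^2}\le C$ and $\|\varrho\|_{L^2(\Omega_\rho)}\le C\eps L/\rho$. With \eqref{point} and \eqref{R0}, this proves (c).

In $\BB_4$ we have $\curl h=0$ and $\dv h=\dv\jj$. Since $\Delta G_R=\delta_0-\eta_R$, it follows that $h=\eta_R*h+\nabla G_R*\dv\jj$ on $\BB_3$. Finally, $\eta_R*F$, $\eta_R*\mathbb QF$ and $\eta_R*\nabla^\perp G*\omega_i$ are all $O(1/R)$. This proves (d). \qed

\end{document}
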